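# An integral Lefschetz theorem for cycles on varieties of small degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X\subset\mathbb P^n_{\mathbb C}$ be defined by equations of degrees $d_1,\dots,d_l$, and let $r\ge2$. If $n\ge\sum(d_i+1)^r+\binom{r+2}2$, we prove that the integral Chow group $\mathrm{CH}_r(X)$ is generated by $r$-planes and that $\mathrm{Griff}_r(X)=0$. No smoothness is assumed. For 2-cycles on hypersurfaces of degree $d$, this replaces Pan's cubic bound by a quadratic one. For $d\ge15$ it gives $\mathrm{CH}_2(X)=\mathbb Z$ under the best bound known with rational coefficients.

## 1. Introduction

We work over an algebraically closed field $k$ of characteristic zero. We write $Z_r$, $\mathrm{CH}_r$ and $A_r$ for the group of $r$-cycles and its quotients by rational and algebraic equivalence. Coefficients are integral. Over $\mathbb C$, the Griffiths group $\mathrm{Griff}_r(X)$ is the kernel of $A_r(X)\to H_{2r}(X,\mathbb Z)$.

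### Known results

Let $X\subset\mathbb P^n_{\mathbb C}$ be a smooth hypersurface of degree $d\ge3$, with Fano scheme of lines $F(X)$.

* **Two-cycles.** Pan [P] proved that $\mathrm{CH}_2(X)=\mathbb Z$ if $F(X)$ is smooth and $n\ge d(2d^2+1)/3$. For $d\ge4$ I know no better bound for this statement, for $\mathrm{Griff}_2(X)=0$, or for integral generation by planes. For cubics, Mboro [M] proved generation by planes for $n\ge8$, and $\mathrm{CH}_2(X)=\mathbb Z$ for $n\ge10$.
* **One-cycles.** Tian and Zong [TZ] proved that lines generate $\mathrm{CH}_1(X)$ if $n\ge d+1$. For smooth $F(X)$, Pan proved $\mathrm{Griff}_1(F(X))=0$ if $d\ge4$ and $n\ge3\binom{d+1}2-d-4$, or if $d=3$ and $n\ge14$. Mboro lowered this to $n\ge\binom{d+1}2+2$. Recent preprints of Hu–Wu [HW] and Tian–Xu [TX] show that $\mathrm{Griff}_1$ vanishes on all smooth projective rationally connected varieties. We do not use these results.
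* **Rational coefficients.** One has $\mathrm{CH}_r(X)\otimes\mathbb Q=\mathbb Q$ if
$$(r+1)(n-r)\ge\binom{d+r+1}{r+1}-1.\tag{1.1}$$
This improves the bound of Esnault–Levine–Viehweg [ELV]. It is due to Lewis for general $X$, to Otwinowska [O] for smooth $X$, and to Hirschowitz–Iyer [HI] for arbitrary hypersurfaces.

### New results

Our numerical condition is
$$n\ \ge\ \sum_{i=1}^l(d_i+1)^r+\binom{r+2}2.\tag{$*$}$$
Throughout, $\mathbb P(V)$ denotes the bundle of lines in $V$.

**Theorem A.** *Let $T$ be a projective $k$-scheme and $V$ a vector bundle of rank $n+1$ on $T$. Let $Y\subset\mathbb P(V)$ be a closed subset whose fibre over every point $\tau\in T$ is the zero set of forms of degrees $d_1,\dots,d_l\ge1$ over $k(\tau)$. If $(*)$ holds, then $A_j(Y)\to A_j(\mathbb P(V))$ is an isomorphism for all $j\le r$.*

**Theorem B.** *Let $X\subset\mathbb P^n$ be the zero set of forms of degrees $d_1,\dots,d_l$. Assume $r\ge2$ and $(*)$.*

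1. *The group $\mathrm{CH}_r(X)$ is generated by $r$-planes, and $\deg:A_r(X)\to\mathbb Z$ is an isomorphism. In particular, $\mathrm{Griff}_r(X)=0$ if $k=\mathbb C$.*
2. *If $k=\mathbb C$ and $\mathrm{CH}_r(X)\otimes\mathbb Q=\mathbb Q$, then $\mathrm{CH}_r(X)=\mathbb Z$. This applies to every hypersurface of degree $d\ge3$ satisfying $(*)$ and (1.1).*

For fixed $r$ and large $d$, (1.1) implies $(*)$. The case $r=2$ reads as follows.

**Corollary C.** *Let $X\subset\mathbb P^n_{\mathbb C}$ be any hypersurface of degree $d\ge3$ with $n\ge(d+1)^2+6$. Then planes generate $\mathrm{CH}_2(X)$, and $\mathrm{Griff}_2(X)=0$. If also $n\ge\frac13\left(\binom{d+3}3+5\right)$, then $\mathrm{CH}_2(X)=\mathbb Z$.*

For $d\ge15$ the second inequality implies the first. The lower bounds on $n$ compare as follows.

| $d$ | 4 | 5 | 10 | 15 | 30 | large $d$ |
|---|---|---|---|---|---|---|
| Pan ($F(X)$ smooth) | 44 | 85 | 670 | 2255 | 18010 | $\sim2d^3/3$ |
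| Here: $\mathrm{CH}_2=\mathbb Z$ | 31 | 42 | 127 | 274 | 1821 | $\sim d^3/18$ |
| Here: planes generate, $\mathrm{Griff}_2=0$ | 31 | 42 | 127 | 262 | 967 | $\sim d^2$ |

We also extend Pan's theorem on $F(X)$ to cycles of every dimension and to singular $F(X)$.

**Corollary D.** *Let $X\subset\mathbb P^n$ be the zero set of forms of degrees $d_1,\dots,d_l$. Suppose that*
$$n\ge\sum_{i=1}^l\sum_{a=2}^{d_i+1}a^r+\binom{r+2}2+1.$$
*Then $A_r(F(X))\to A_r(G(2,n+1))$ is an isomorphism. In particular, $\mathrm{Griff}_r(F(X))=0$ if $k=\mathbb C$.*

**Sharpness and scope.** A general hypersurface contains an $r$-plane only if $(r+1)(n-r)\ge\binom{d+r}r$. So the order of growth $d^r$ in Theorem B(1) is optimal.

In Theorem A the leading constant is also optimal. For $d$ prime, consider $\sum_{I\in\{0,\dots,d-1\}^r}t^Ix_I^d=0$ in $\mathbb P^{d^r-1}$ over $k(t_1,\dots,t_r)$. In a field extension of degree prime to $d$, some extension of the lexicographic valuation has ramification index prime to $d$. The nonzero terms then have distinct values, so there is no solution. Hence Theorem A fails for $T=(\mathbb P^1)^r$ and $n=d^r-1$.

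We do not improve the rational bound (1.1), Mboro's bounds for 2-cycles on smooth cubics, or the results above for one-cycles on smooth varieties.

### Method

The Tsen–Lang count shows that any two points of $X$ over a function field of dimension $r$ are joined by a chain of one-parameter families. The corresponding $r$-cycles therefore differ, modulo algebraic equivalence, by exceptional divisors. These are $(r-1)$-dimensional families of rational curves.

We view such a family as a point of a variety of polynomial maps. That variety again has small degree, which allows an induction on $r$. Two precautions are needed. Limits of curves have automorphisms, so the induction must be equivariant. We must also restrict to a linear space of polynomials in which every degeneration produces simpler curves.

Using connectedness of spaces of polynomials to break rational curves is an idea of Tian and Zong [TZ]. The filtration by cycles swept out by linear spaces comes from [ELV]. Playing divisibility against bounded torsion follows [TZ] and [P].

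## 2. Preliminaries

A *field of dimension $r$* is a finitely generated extension of $k$ of transcendence degree $r$. A *divisorial valuation* $v$ of such a field is a valuation with value group $\mathbb Z$, trivial on $k$, whose residue field $k(v)$ has dimension $r-1$. Its restriction to a subfield containing $k$ is trivial or a multiple of a divisorial valuation.

**Lemma 2.1.** *Let $L$ have dimension $r$. Consider forms of degrees $e_1,\dots,e_q\ge1$ in $M$ variables over $L$.*

1. *If $M>\sum e_i^r$, they have a nontrivial common zero over $L$.*
2. *If $M\ge\sum e_i^r+2$, any two such zeros lie in a connected closed subset of $\mathbb P(H)$ consisting of zeros, for some finite-dimensional $k$-subspace $H\subset L^M$.*

*Proof.* Choose a finite-dimensional subspace $H_1\subset L$ containing $1$, generators of $L$, the coefficients of the forms, and the coordinates of the given zeros. Let $H_a$ be the span of the $a$-fold products, and put $h(a)=\dim H_a$. This is the Hilbert function of an $r$-dimensional projective variety, so $h(ea+1)/h(a)\to e^r$.

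The zeros in $\mathbb P(H_a^M)$ are defined by $\sum h(e_ia+1)$ equations. For large $a$, this number is at most $Mh(a)-1$ in case 1 and at most $Mh(a)-2$ in case 2. A subset of $\mathbb P^D$ defined by at most $D$ equations is nonempty. One defined by at most $D-1$ equations is connected [L, §3.3]. ∎

### Torus actions

A *base* $(\Gamma,T)$ is a torus $\Gamma$ acting on a reduced $k$-scheme $T$ of finite type, such that $[T/\Gamma]$ is a separated Deligne–Mumford stack with projective coarse space $T/\Gamma$. The stabilizer $G_\tau$ of a field-valued point is a finite subgroup of $\Gamma(k)$, and only finitely many subgroups occur.

The following standard operations produce new bases:

* passing to a closed invariant subset;
* passing to $(\Gamma\times\mathbb G_m,\,V\setminus0)$, for an equivariant vector bundle $V$;
* composing the action with an isogeny of tori;
* dividing $\Gamma$ by a finite subgroup that acts trivially.

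Pushforward to the coarse space is exact and preserves coherence [AV, Lemma 2.3.4]. Serre's theorem therefore gives the following.

**(G)** *Let $H$ be an equivariant vector bundle, and let $A$ be the pullback of a sufficiently ample line bundle on $T/\Gamma$. The finite-dimensional space of invariant sections of $H\otimes A$ surjects onto $(H\otimes A)_\tau^{G_\tau}$ for every closed point $\tau$.*

Note that $G_\tau$ acts trivially on $A_\tau$.

Two points of $T(L)$ are *conjugate* if they lie in the same $\Gamma(\bar L)$-orbit. Let $v$ be a divisorial valuation of a field $\Lambda$, with uniformizer $\varpi$, and let $\tau\in T(\Lambda)$. By the valuative criterion, some conjugate of $\tau$ is integral. Up to units, the conjugating element is $\varepsilon(\varpi)$ for a rational cocharacter $\varepsilon$ of $\Gamma$.

Thus $\varepsilon(\varpi)\tau$ is integral over some $\Lambda(\varpi^{1/M})$. This field has residue field $k(v)$, so we obtain a *reduction* $\tau_v\in T(k(v))$. By separatedness, $\varepsilon$ is unique and the following holds.

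**(R)** *If a point over a valued extension of $\Lambda$ is integral and conjugate to $\tau$, then its reduction is conjugate to $\tau_v$.*

## 3. The key proposition

Fix degrees $d_1,\dots,d_l\ge1$. Write $\hat\Gamma=\Gamma\times\mathbb G_m$, where the second factor acts on vector bundles by scalars.

**Definition.** A *system of type $(N;c_1,\dots,c_l)$* consists of a base $(\Gamma,T)$, equivariant vector bundles $V$ and $R$ with $R$ of rank $\rho>0$, and a closed $\hat\Gamma$-invariant subset $U\subset V\setminus0$. For every field $L\supset k$ and every $\tau\in T(L)$ we require the following, where $\nu=\rho/|G_\tau|$.

* **(S1)** Every character of $G_\tau$ occurs exactly $\nu$ times in $R_\tau$ and at least $N\nu$ times in $V_\tau$.
* **(S2)** The fibre $U_\tau$ is cut out in $V_\tau\setminus0$ by $G_\tau$-semi-invariant forms over $L$, divided into $l$ classes. Class $i$ consists of forms of degree $d_i$, and contains at most $c_i\nu$ forms of each character.

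Since $(\hat\Gamma,U)$ is a base, points of $U$ have reductions.

**Definition.** Let $\mathcal Z$ be a torsion-free abelian group and $\mathcal N\subset\mathcal Z$ a subgroup. An *$r$-cycle function* assigns an element $\varphi(y)\in\mathcal Z$ to each field $L$ of dimension $r$ and each $y\in U(L)$, subject to two conditions.

* **(C1)** If $L\hookrightarrow L'$ is a finite extension over $k$, and $y'\in U(L')$ is conjugate to $y\in U(L)$, then $\varphi(y')=[L':L]\,\varphi(y)$.
* **(C2)** Let $\Lambda$ have dimension $r+1$, let $y\in U(\Lambda)$, and let $B$ be a smooth projective curve with $k(B)\subset\Lambda$. For $b\in B(k)$ with uniformizer $\pi_b$, form
$$\sum_v v(\pi_b)\,\varphi(y_v),$$
summed over the divisorial valuations of $\Lambda$ centred at $b$. This sum has finitely many nonzero terms, and its class modulo $\mathcal N$ is independent of $b$.

**Definition.** Let $L$ have dimension $r$. A point $y\in U(L)$ is *linear* if there are a subfield $\kappa\subset L$ of dimension $r-1$ and an expression
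$$y=g\cdot(\tau,\ v_0+\theta v_1)$$
with the following properties:

* $\tau$ and $v_0,v_1\in V_\tau$ are defined over $\bar\kappa\subset\bar L$, and $\theta\in\bar L$;
* $g\in\hat\Gamma(\bar L)$, and some positive power of its $\Gamma$-component lies in $\Gamma(L)$.

There are no linear points when $r=0$.

**Proposition 3.1.** *Consider a system with*
$$N\ge\sum_ic_i(d_i+1)^r+\binom{r+2}2+1.\tag{3.1}$$
*Let $\varphi$ be an $r$-cycle function that sends all linear points into $\mathcal N$. If $L$ has dimension $r$ and $y_0,y_1\in U(L)$ lie over the same point of $T(L)$, then $\varphi(y_0)\equiv\varphi(y_1)\pmod{\mathcal N}$.*

The proof occupies Sections 4–6. In Sections 4 and 5 we fix a system satisfying (3.1), with $r\ge1$.

## 4. Curves

A *curve* is a point $y\in U(\kappa(\xi))$, with $\kappa$ of dimension $r-1$ and $\xi$ an indeterminate, together with a presentation
$$y=\gamma(t)\cdot(\tau,s(t)),\qquad t^m=\xi.$$
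Here $\gamma$ is a cocharacter of $\hat\Gamma$, $\tau\in T(\kappa)$, and $s\in V_\tau[t]$. The condition that $y$ be defined over $\kappa(\xi)$ is
$$\gamma(\zeta)\cdot(\tau,s(\zeta t))=(\tau,s(t))\qquad(\zeta\in\mu_m).\tag{4.1}$$

Let $\gamma_\Gamma$ be the $\Gamma$-component of $\gamma$. The curve is *normalized* if $s$ has no zero in $\bar\kappa$ and $\gamma_\Gamma:\mu_m\to G_\tau$ is injective.

Every curve is conjugate to a normalized one. Indeed, by (4.1) the greatest common divisor of the coordinates of $s$ has the form $t^ah(\xi)$. Divide by $h(\xi)$ and absorb $t^a$ into $\gamma$. If $\gamma_\Gamma$ is trivial on $\mu_{m'}\subset\mu_m$, then (4.1) at $t=0$ shows that $\gamma$ is trivial there too. So $\gamma$ and $s$ depend only on $t^{m'}$, which we take as the new variable.

For a normalized curve with $s=a_0+\dots+a_et^e$ and $a_e\ne0$, define the *complexity* $(\delta,\omega)$ as follows.

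* Put $\delta=e/m$.
* If $m>1$, put $\omega=r$.
* If $m=1$, let $\omega\le r-1$ be the dimension of the closure of the image of $(\tau,a_e)$ in $(V\setminus0)/\hat\Gamma$.

The integer $m$ is bounded by the orders of the stabilizers. Hence complexities are well-ordered lexicographically.

**Lemma 4.1.** *Let $F$ have dimension $r$, and let $\tau\in T(F)$. Consider one of the following situations.*

* *(a) $\Lambda=F(B)$ for a smooth projective $k$-curve $B$, the point $y\in U(\Lambda)$ lies over $\tau$, and $v$ is a divisorial valuation of $\Lambda$ centred at a closed point of $B$.*
* *(b) $\Lambda=F(\xi)$, the point $y\in U(\Lambda)$ has the form $\gamma(t)\cdot(\tau,s(t))$ with $t^m=\xi$, and $v$ is a divisorial valuation of $\Lambda$.*

*Suppose that $v|_F$ is a positive multiple of a divisorial valuation $w$. Then $k(v)=\kappa(\xi_v)$ with $\kappa/k(w)$ finite, and $y_v$ is conjugate to a normalized curve over $\kappa(\xi_v)$.*

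*Proof.* Let $\varpi$ be a uniformizer of $w$. We first find $\kappa$, $\xi_v$ and a uniformizer $\varpi_v$ of $v$ such that
$$\varpi/\varpi_v^{v(\varpi)},\ \text{ and in case (b) also }\ \xi/\varpi_v^{v(\xi)},\ \text{ have residues in }\kappa^*\xi_v^{\mathbb Z}.\tag{4.2}$$

Consider the regular surface $B\times\operatorname{Spec}\mathcal O_w$, respectively $\mathbb P^1_{\mathcal O_w}$. If the centre of $v$ is the whole special fibre, we are in case (b). Then take $\varpi_v=\varpi$ and let $\xi_v$ be the residue of $\xi$.

Otherwise, blow up the centre of $v$ repeatedly. By the theorem of Zariski and Abhyankar [A, Proposition 3], after finitely many steps $v$ is the order valuation at a closed point. Let $\kappa$ be its residue field. The special fibre, together with the sections $0,\infty$ in case (b), is a simple normal crossings divisor, and so is its reduced total transform. Thus $\varpi$, and $\xi$ in case (b), are units times Laurent monomials in local parameters $x_1,x_2$. Take $\varpi_v=x_1$ and let $\xi_v$ be the residue of $x_2/x_1$. This proves (4.2).

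Now compute $y_v$ using $\varpi_v$. Choose $\varepsilon$ with $\varepsilon(\varpi)\tau$ integral. Up to a torsion element of $\Gamma$, the $T$-component of $y_v$ is the reduction of
$$\varepsilon\big(\varpi_v^{v(\varpi)}/\varpi\big)\cdot\gamma_\Gamma\big((\xi/\varpi_v^{v(\xi)})^{1/m}\big)\cdot\varepsilon(\varpi)\tau,$$
where the middle factor is omitted in case (a). By (4.2), this reduction equals $\gamma_1(t_v)\tau_1$, where $t_v$ is a root of $\xi_v$, $\gamma_1$ is a cocharacter of $\Gamma$, and $\tau_1\in T(\bar\kappa)$.

The point $\tau_1$ is also defined over $\kappa(t_v)$, so $\tau_1\in T(\kappa)$. Hence $\gamma_1(t_v)^{-1}y_v$ is a vector in $V_{\tau_1}\otimes\kappa(t_v)$. Clearing denominators by an element of $\kappa[\xi_v]$ gives a curve, which we then normalize. ∎

## 5. A system of deformations of a curve

Fix a normalized curve $y_*=\gamma(t)\cdot(\tau_*,s_*(t))$ over $\kappa(\xi)$, with $e=\deg s_*\ge2$. Let $u_*$ and $x_*$ be its constant and leading coefficients. Both are nonzero. We construct a new system whose points are deformations of $s_*$.

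### The group

The torus $\tilde\Gamma=\hat\Gamma\times\mathbb G_m$ acts on pairs $(\tau,s)$ by
$$(g,\beta)\cdot(\tau,s(t))=g\cdot(\tau,s(\beta t)).$$
Condition (4.1) says that $(\tau,s)$ is fixed by
$$K=\{(\gamma(\zeta),\zeta):\zeta\in\mu_m\}.$$
Let $V_j$ and $R_j$ denote $V$ and $R$ with $(g,\beta)$ acting as $\beta^jg$. Thus $V_j$ is the space of coefficients of $t^j$. We use the same symbols for their pullbacks.

### Fixing translations when $m=1$

Suppose $m=1$. We may take $\gamma$ trivial. Let $T_x\subset V\setminus0$ be the smallest closed $\hat\Gamma$-invariant subset containing $(\tau_*,x_*)$. It is irreducible, and $\dim T_x/\hat\Gamma=\omega\le r-1$. On $T_x$, the bundle $V$ has a tautological invariant section $x$.

The stabilizer of a point $(\tau,x)$ embeds in $G_\tau$. By (S1), its invariants in $V_\tau^\vee$ have dimension at least $N>\omega$. By (G) and a dimension count, a general equivariant map $\ell:V\to A$ on $T_x$ is surjective everywhere, and $\ell(x)$ is not identically zero. Fix such an $\ell$.

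Then $\ell(x_*)\ne0$. After translating $t$ by an element of $\kappa$, we may assume that the coefficient of $t^{e-1}$ in $s_*$ lies in $\ker\ell$. This changes neither the complexity nor, by (C1), the value of any cycle function. From now on, $u_*$ denotes the constant coefficient after this translation.

### The new base

Let $m$ be arbitrary again. The space $(V_0\setminus0)\times_T(V_e\setminus0)$ is a base for $\tilde\Gamma$, because $(h,\alpha,\beta)\mapsto(h,\alpha,\alpha\beta^e)$ is an isogeny. Write its points as $\tau'=(\tau,u,x)$.

Let $T'$ be the smallest closed invariant subset containing $\tau_*'=(\tau_*,u_*,x_*)$. Then $T'$ is irreducible, $K$ acts trivially on it, and
$$\dim T'-\dim\tilde\Gamma\le r-1.$$
If $m=1$, then $T'$ maps to $T_x$.

Let $\tilde G\subset\tilde\Gamma$ be the stabilizer of $\tau'$. The kernel of $\tilde G\to G_\tau$ is $\mu_e=\{(1,1,\beta):\beta^e=1\}$. Let $\bar G$ be the image, and put $\nu'=\rho/|\bar G|$. Condition (S1) gives:

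**(M)** *The characters of $\tilde G$ occurring in the fibres of $R_j$ and $V_j$ are those that restrict to $\beta\mapsto\beta^j$ on $\mu_e$. Each occurs exactly $\nu'$ times in $R_j$ and at least $N\nu'$ times in $V_j$.*

Put $N'=N-r-1$ and $E=R_0^{\oplus N'}\otimes A^{-1}$, where $A$ now comes from a sufficiently ample line bundle on $T'/\tilde\Gamma$.

**Lemma 5.1.** *There are equivariant maps $\psi_0:E\to V_0$ and $\psi_e:E\to V_e$ on $T'$ with the following property. For every $\tau'=(\tau,u,x)$, every scalar $\lambda$ and every nonzero $z\in E_{\tau'}$, the vectors*
$$\lambda u+\psi_0z,\qquad\lambda x+\psi_ez$$
*are linearly independent in $V_\tau$.*

*Proof.* It suffices to consider closed points. Let $\Psi$ be the finite-dimensional space of equivariant pairs $\psi=(\psi_0,\psi_e)$. Stratify $T'$ by the stabilizer $\tilde G$. On one stratum, fix a set of $q\ge1$ characters occurring in $E$. Consider those $z$ whose nonzero isotypic components belong to exactly these characters.

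For fixed $\tau'$, $[\lambda:z]$ and $[a:b]\in\mathbb P^1$, consider the equation
$$a(\lambda u+\psi_0z)+b(\lambda x+\psi_ez)=0.$$
Its solution set in $\Psi$ is empty or has codimension at least $qN\nu'$. Indeed, suppose $a\ne0$. By (G) and (M), $\psi_0z$ can be any vector in a sum of $q$ isotypic components of $V_0$, independently of $\psi_e$. The case $b\ne0$ is symmetric.

The points $[\lambda:z]$ and $[a:b]$ depend on $qN'\nu'+1$ parameters. So the bad pairs $(\tau',\psi)$ form a constructible set of dimension at most
$$\dim T'+\dim\Psi+1-q\nu'(r+1)\le\dim T'+\dim\Psi-r.$$
This set is invariant under $\tilde\Gamma$, which acts trivially on $\Psi$ and with finite stabilizers on $T'$. Its image in $\Psi$ therefore has dimension at most $\dim\Psi-1$. There are finitely many strata and sets of characters, so a general $\psi$ works. ∎

### The new system

Put
$$\tilde V=\mathcal O\oplus E\oplus V_1\oplus\dots\oplus V_{e-1},$$
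with $V_{e-1}$ replaced by its subbundle $\ker\ell$ if $m=1$. We embed $\tilde V$ equivariantly in the bundle of polynomials $s=\sum_{j=0}^ea_jt^j$, by sending $(\lambda,z,a_1,\dots,a_{e-1})$ to
$$s=(\lambda u+\psi_0z)+a_1t+\dots+a_{e-1}t^{e-1}+(\lambda x+\psi_ez)t^e.$$
By Lemma 5.1 this map is injective on fibres, and every $s\in\tilde V_{\tau'}$ satisfies:

* **(P1)** $a_0=0$ if and only if $a_e=0$.
* **(P2)** If $a_0$ and $a_e$ are nonzero and proportional, then $a_e$ is a multiple of $x$.

Define
$$\Gamma'=\tilde\Gamma/K,\qquad V'=\tilde V^K,\qquad R'=(R_0\oplus\dots\oplus R_{e-1})^K.$$
Let $U'\subset V'\setminus0$ be the closed set of pairs $(\tau',s)$ such that all values of $s$ lie in $U_\tau\cup\{0\}$. Taking $\lambda=1$ and $z=0$ shows that $(\tau_*',s_*)\in U'(\kappa)$.

**Lemma 5.2.** *These data form a system of type $(N';(d_1+1)c_1,\dots,(d_l+1)c_l)$. It satisfies (3.1) with $r-1$ in place of $r$.*

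*Proof.* By (M), each character of $\tilde G$ occurs exactly $\nu'$ times in $R_0\oplus\dots\oplus R_{e-1}$. It occurs at least $N'\nu'$ times in $\tilde V$, since $N\nu'-1\ge N'\nu'$. Taking $K$-invariants keeps exactly the characters of the new stabilizer $\tilde G/K$. This proves (S1), with $\nu'$ in place of $\nu$.

Let $f$ be a form of class $i$ at $\tau$, with $f(hv)=\chi(h)f(v)$ for $h\in G_\tau$. For $0\le j\le d_ie$, the coefficient of $t^j$ in $f(s(t))$ is a form of degree $d_i$ on $\tilde V_{\tau'}$. Its character is
$$(h,\alpha,\beta)\mapsto\chi(h)\alpha^{d_i}\beta^j.$$
This character determines $j$ modulo $e$, which leaves at most $d_i+1$ values of $j$. Given $j$, it determines $\chi|_{\bar G}$, which leaves at most $c_i\nu'$ forms $f$. Forms whose character is nontrivial on $K$ vanish on $V'$. This proves (S2).

The last assertion follows from $\binom{r+2}2-(r+1)=\binom{r+1}2$. ∎

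## 6. Proof of Proposition 3.1

We use induction on $r$, for all systems at once.

### Step 1. Reduction to curves

Let $y_0,y_1$ lie over $\tau\in T(L)$. We have $\dim V_\tau\ge N\rho$, and there are at most $c_i\rho$ equations in class $i$. So Lemma 2.1(2) applies.

Points of a connected projective scheme are joined by chains of irreducible curves. We may therefore assume that, up to scalars, $y_0$ and $y_1$ are two values of a morphism $B\to\mathbb P(H)$, where $B$ is a smooth projective curve and all values are zeros of the equations. This morphism gives a point $y\in U(L(B))$ over $\tau$.

For $b\in B(k)$, exactly one divisorial valuation $v$ centred at $b$ is trivial on $L$. It has $v(\pi_b)=1$ and residue field $L$, and $y_v$ is conjugate to the value at $b$. If $r=0$ there are no other valuations, and (C2) finishes the proof.

If $r\ge1$, the other valuations give curves, by Lemma 4.1(a). By (C2), it suffices to prove the following.

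**Claim.** *Every normalized curve $y_*$ satisfies $\varphi(y_*)\in\mathcal N$.*

We use a second induction, on the complexity $(e/m,\omega)$ of $y_*$. If $e\le1$, then $y_*$ is linear. So assume $e\ge2$, and form the system of Section 5.

For $L$ of dimension $r-1$ and $y'=(\tau',s)\in U'(L)$, the point $\gamma(t)\cdot(\tau,s(t))$ lies in $U(L(\xi))$ by (4.1). Define
$$\varphi'(y')=\varphi\big(\gamma(t)\cdot(\tau,s(t))\big).$$
We will show that $\varphi'$ satisfies the hypotheses of the proposition for $r-1$.

### Step 2. Condition (C1) and linear points

The function $\varphi'$ is multiplied by the degree under finite field extensions, because $\varphi$ is. Two conjugate points of $U'$ give pairs $(\tau,s)$ that differ by some $(g,\beta)\in\tilde\Gamma$ over a finite extension. The associated points of $U$ then differ by conjugation and by the field automorphism $\xi\mapsto\beta^m\xi$. Since $\mathcal Z$ is torsion-free, (C1) for $\varphi'$ follows.

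Next let $y'=g'\cdot(\tau_0',s_0+\theta s_1)$ be linear, relative to a subfield $\kappa_0\subset L$ of dimension $r-2$. Lift the $\Gamma'$-component of $g'$ to $(g,\beta)\in\tilde\Gamma(\bar L)$. Some positive power of this lift lies in $\tilde\Gamma(L)$. Up to a scalar, the associated point of $U$ is
$$\gamma(t)g\cdot\big(\tau_0,\ s_0(\beta t)+\theta s_1(\beta t)\big).$$
For sufficiently divisible $M$, this point is linear relative to $\kappa_0((\beta t)^M)\subset L(\xi)$. Hence $\varphi'(y')\in\mathcal N$.

### Step 3. Condition (C2): the main terms

Let $F\supset k(B)$ have dimension $r$, and let $y'=(\tau',s)\in U'(F)$. Put
$$y=\gamma(t)\cdot(\tau,s(t))\in U(F(\xi)).$$
Every divisorial valuation of $F(\xi)$ centred at $b$ lies over a divisorial valuation $w$ of $F$ centred at $b$. For each such $w$, we will find a valuation $v_w$ over it with
$$v_w(\pi_b)\,\varphi(y_{v_w})=w(\pi_b)\,\varphi'(y_w').\tag{6.1}$$
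We will then show that
$$\varphi(y_v)\in\mathcal N\quad\text{for every other divisorial valuation $v$ over $w$.}\tag{6.2}$$
Together with (C2) for $\varphi$, these two statements give (C2) for $\varphi'$, including the finiteness.

Let $\varpi$ be a uniformizer of $w$. Take the rational cocharacter that makes $y'$ integral, and lift it to $\tilde\Gamma\times\mathbb G_m$. Over some $F_1=F(\varpi^{1/M})$ we obtain an integral point $(\tau_1',s_1)$ of $U'$. Write its reduction as
$$y_w'=\big((\bar\tau,\bar u,\bar x),\ \bar s\big),\qquad\bar s=\sum\bar a_jt^j\ne0.$$
The point $y$ is conjugate to $\gamma(t_1)\cdot(\tau_1,s_1(t_1))$, where $t_1=t/\beta$ and $\beta$ is a rational power of $\varpi$. Write $\beta^m=\varpi^{i/q}$ with $i/q$ in lowest terms, and put $\xi_1=t_1^m$.

Let $v_w$ be the normalized restriction to $F(\xi)$ of the Gauss valuation of $F_1(\xi_1)$. Its ramification index over $w$ is $q$, and its residue field is $k(w)(\bar\xi_1^{\,q})$.

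By (R), $y_{v_w}$ is conjugate to $\gamma(\bar t_1)\cdot(\bar\tau,\bar s(\bar t_1))\in U(k(w)(\bar\xi_1))$. So (C1) gives $\varphi'(y_w')=q\,\varphi(y_{v_w})$. Since $v_w(\pi_b)=q\,w(\pi_b)$, this proves (6.1).

### Step 4. Condition (C2): the other terms

Let $v\ne v_w$ lie over $w$. By Lemma 4.1(b), $y_v$ is conjugate to a normalized curve
$$\gamma_v(t_v)\cdot(\tau_v,s_v(t_v)),\qquad t_v^{m_v}=\xi_v,\qquad k(v)=\kappa_v(\xi_v).$$
Put $\delta_v=\deg s_v/m_v$. To prove (6.2), it suffices to show that $y_v$ is conjugate to a normalized curve of smaller complexity than $y_*$.

**A formula for $\delta_v$.** Extend $v$ to $\bar F(t)$, and write the extension as an absolute value. The residue field of $\bar F$ is an algebraic closure $\bar\kappa_v$ of $\kappa_v$. A residually transcendental valuation on a rational function field over an algebraically closed field is the Gauss valuation in some affine coordinate. Call this coordinate, and also its residue, $t'$.

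Expand $s_1(t_1)$ in $t'$, and scale it to be integral with nonzero reduction $\sigma(t')$. By (R), $y_v$ is conjugate to $(\bar\tau,\sigma(t'))$. So some $g\in\Gamma$ satisfies
$$g\bar\tau=\tau_v,\qquad g[\sigma(t')]=[s_v(t_v)]\ \text{ in }\mathbb P(V_{\tau_v}).\tag{6.3}$$
Since stabilizers are finite, $g$ is defined over $\bar\kappa_v$. Comparing the degrees of the two maps to projective space in (6.3) gives
$$\delta_v\le\frac{\deg\sigma}{[\bar\kappa_v(t'):\bar\kappa_v(\xi_v)]}.\tag{6.4}$$

**Rescaling.** Choose $\alpha\in\bar F^*$ with $|\alpha|=|t_1|$, and put $t_2=t_1/\alpha$. Scale $s_1(\alpha t_2)$ to an integral polynomial $s_2(t_2)$ with nonzero reduction $\bar s_2$. If $|t_1|=1$, take $\alpha=1$ and $s_2=s_1$. Let $e_2\le e$ be the difference between the highest and lowest exponents in $\bar s_2$. Then
$$|\alpha|\ne1\ \Longrightarrow\ e_2<e.\tag{6.5}$$
Indeed, if $e_2=e$, the coefficients of $1$ and $t_2^e$ in $s_2$ both have maximal size. Then $\bar s=\bar a_0$ if $|\alpha|>1$, and $\bar s=\bar a_et^e$ if $|\alpha|<1$. Both contradict (P1).

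**Case 1: the residue of $t_2$ is transcendental over $\bar\kappa_v$.** We may take $t'=t_2$, so that $\sigma=\bar s_2$. Since $v\ne v_w$, we have $|\alpha|\ne1$. Dividing $\sigma$ by a power of $t'$ does not affect (6.3), so in (6.4) we may replace $\deg\sigma$ by $e_2$.

The group $\mu_m$ preserves the valuation. It acts faithfully on $\bar\kappa_v(t')$ and trivially on $\bar\kappa_v(\xi_v)$. Hence $\delta_v\le e_2/m<e/m$, and the complexity has dropped.

**Case 2: the residue of $t_2$ is some $p\in\bar\kappa_v^*$.** Then $t_2=\alpha'+\beta't'$, where $\alpha'$ reduces to $p$ and $|\beta'|<1$. Let $\mu$ be the order of vanishing of $\bar s_2$ at $p$.

In the Taylor expansion of $s_2$ at $\alpha'$, all coefficients are integral and the $\mu$-th has nonzero reduction. Therefore $\deg\sigma\le\mu$. If equality holds, the leading coefficient of $\sigma$ is proportional to the $\mu$-th Taylor coefficient of $\bar s_2$ at $p$.

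By (4.1), $\bar s_2$ vanishes to order $\mu$ at each of the $m$ points $\zeta p$. Consequently
$$\delta_v\le\deg\sigma\le\mu\le e_2/m\le e/m.$$
We are done unless $\delta_v=e/m$. In that case (6.4) and (6.5) give
$$\alpha=1,\qquad\bar s=\bar a_e\,(t^m-p^m)^{e/m},\qquad\bar\kappa_v(t')=\bar\kappa_v(\xi_v).$$
By (P2), $\bar a_e$ is a nonzero multiple of $\bar x$. So is the leading coefficient of $\sigma$.

By (6.3), the point $[s_v(t_v)]$ is now defined over $\bar\kappa_v(\xi_v)\cap\kappa_v(t_v)=\kappa_v(\xi_v)$. Hence $y_v$ is conjugate to a normalized curve with $m_v=1$ and the same $\delta_v$. If $m>1$, this curve has smaller complexity than $y_*$.

It remains to treat $m=1$. We first check that $t'=\infty$ is a $\kappa_v$-rational point of the $\xi_v$-line. Choose $P/Q\in F(\xi)$ with transcendental residue, where $P,Q\in F[\xi]$. After taking a power and scaling by an element of $F$, both $P$ and $Q$ are units for $v$. Their residues lie in $k(v)\cap\bar\kappa_v[t']$, and one of them is nonconstant. Its only pole is $t'=\infty$, so this point is Galois-invariant.

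After a Möbius transformation over $\kappa_v$, this point is $\xi_v=\infty$. By (6.3), the leading coefficient of the resulting curve is conjugate to $(\bar\tau,\bar x)$. But $\bar a_{e-1}=-ep\,\bar a_e$ lies in $\ker\ell$, so $\ell(\bar x)=0$. Thus $(\bar\tau,\bar x)$ lies in a proper closed invariant subset of the irreducible set $T_x$, and $\omega$ has dropped.

This proves (6.2). So $\varphi'$ is an $(r-1)$-cycle function.

### Step 5. Conclusion

We look for a point of $U'(\kappa)$ over $\tau_*'$ of the form $s=at$. The vector $a$ must lie in the fibre of $V_1^K$. This fibre is an eigenspace of the subgroup $\gamma_\Gamma(\mu_m)\subset G_{\tau_*}$, which has order $m$. By (S1), it has dimension at least $N\rho/m$.

A form in class $i$ that is nonzero on this eigenspace has a prescribed character on $\gamma_\Gamma(\mu_m)$. There are at most $c_i\rho/m$ such forms. We also need the linear condition $\ell(a)=0$ if $m=1$ and $e=2$. Since $\rho\ge m$, (3.1) gives
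$$N\rho/m>1+\sum_ic_id_i^{r-1}\rho/m.$$
So Lemma 2.1(1) provides a nonzero solution $a$ over $\kappa$.

By Lemma 5.2 and Steps 2–4, the proposition for $r-1$ applies to $\varphi'$. It gives
$$\varphi(y_*)=\varphi'(\tau_*',s_*)\equiv\varphi'(\tau_*',at)=\varphi\big(\gamma(t)\cdot(\tau_*,at)\big)\pmod{\mathcal N}.$$
The last point is linear, so $\varphi(y_*)\in\mathcal N$. This proves the Claim and Proposition 3.1. ∎

## 7. Proof of Theorem A

We give all parameter schemes their reduced structure. Let $L$ have dimension $r$, and let $y$ be an $L$-point of a projective scheme. Write $[y]$ for the $r$-cycle $[L:k(y)]\cdot\overline{\{y\}}$ if the degree is finite, and put $[y]=0$ otherwise.

Let $Y\subset\mathbb P(V)$ be closed, with $T$ projective. Let $F_j$ be the projective scheme of $j$-planes in the fibres of $Y\to T$. The universal plane defines a cylinder map $Z_{r-j}(F_j)\to Z_r(Y)$, which preserves algebraic equivalence. Call its image $\mathrm{Lin}_j$. A $j$-plane $\Pi$ over a field of dimension $r-j$ thus defines a cycle $[\Pi]\in\mathrm{Lin}_j$, the cycle of its generic point.

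A pencil of hyperplanes sweeps out a projective space birationally. Therefore
$$Z_r(Y)=\mathrm{Lin}_0\supset\mathrm{Lin}_1\supset\dots\supset\mathrm{Lin}_r\supset\mathrm{Lin}_{r+1}=0.$$
Let $\mathrm{Alg}\subset Z_r(Y)$ be the subgroup of algebraically trivial cycles.

**Lemma 7.1.** *Suppose the fibres of $Y$ are defined by forms of degrees $e_1,\dots,e_q$, and $\operatorname{rank}V\ge\sum(e_i+1)^r+\binom{r+2}2+1$. Let $L$ have dimension $r$. If $y_0,y_1\in Y(L)$ lie over the same point of $T(L)$, then $[y_0]-[y_1]\in\mathrm{Lin}_1+\mathrm{Alg}$.*

*Proof.* Apply Proposition 3.1 with $\Gamma$ trivial, $R=\mathcal O$, and $U$ the punctured cone over $Y$. Take $\mathcal Z=Z_r(Y)$, $\mathcal N=\mathrm{Lin}_1+\mathrm{Alg}$ and $\varphi(y)=[y]$. Condition (C1) is clear.

For (C2), choose a normal projective model $W$ of $\Lambda$ with morphisms to $Y$ and $B$. A valuation with $[y_v]\ne0$ has an $r$-dimensional centre on $W$, so it is the valuation of a prime divisor. The sum in (C2) is therefore the pushforward of the fibre $W_b$. These cycles are algebraically equivalent.

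Finally, let $y$ be linear. Replace $\kappa$ by its algebraic closure in $L$, so that $\tau\in T(\kappa)$. The closure of the image of $y$ in $\mathbb P(V_\tau)$ is geometrically integral over $\kappa$. Over $\bar\kappa$ it lies in the span of $v_0,v_1$. If it is a point, then $[y]=0$. Otherwise it is a line $\Pi\subset Y_\tau$ defined over $\kappa$, and $[y]$ is a multiple of $[\Pi]$. ∎

Now assume the hypotheses of Theorem A. Let $S\subset V_\tau$ be a subspace of dimension $j$ with $\mathbb P(S)\subset Y_\tau$. The $j$-planes in $Y_\tau$ containing $\mathbb P(S)$ form a closed subset of $\mathbb P(V_\tau/S)$.

To obtain its equations, choose a complement to $S$ and expand the forms in the coordinates of $S$. A form of degree $d$ contributes
$$\binom{d+j-1}{j}\le d^{\,j}\quad\text{forms, of degrees between $1$ and $d$.}\tag{7.1}$$
For $j\ge1$, at most $d^{j-1}$ of these have any given degree.

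**Lemma 7.2.** *Let $0\le j\le r$ and $\tau\in T(L)$.*

1. *If $L$ is finitely generated of transcendence degree at most $r-j$ over an algebraically closed extension of $k$, then $Y_\tau$ contains a $j$-plane over $L$.*
2. *If $L$ has dimension $r-j$, any two $j$-planes $\Pi,\Pi'\subset Y_\tau$ over $L$ satisfy $[\Pi]-[\Pi']\in\mathrm{Lin}_{j+1}+\mathrm{Alg}$.*

*Proof.* For part 1, build the plane one dimension at a time, using (7.1) and Lemma 2.1(1). That lemma holds over any algebraically closed ground field.

For part 2, suppose first that $j=r$, so $L=k$. The space of flags $\mathbb P^0\subset\dots\subset\mathbb P^r\subset Y_\tau$ is a tower of proper morphisms. By (7.1) and $(*)$, their fibres are nonempty and connected. So the space of $r$-planes in $Y_\tau$ is connected, which proves this case.

Let $j<r$, and suppose that $\Pi$ and $\Pi'$ share a $(j-1)$-plane. This is automatic if $j=0$. Apply Lemma 7.1 in dimension $r-j$ to the space of flags $\mathbb P(S)\subset\Pi$. This space lies in $\mathbb P(V/S)$ over $F_{j-1}$, where $F_{-1}=T$. The numerical hypothesis holds because
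$$n-j\ge\sum_id_i^j(d_i+1)^{r-j}+\binom{r-j+2}2.$$
A line in a fibre of this space is a pencil of $j$-planes sweeping out a $(j+1)$-plane. Applying the cylinder map gives $[\Pi]-[\Pi']\in\mathrm{Lin}_{j+1}+\mathrm{Alg}$.

In general, let $1\le j<r$, and regard $\Pi\ne\Pi'$ as vector subspaces. Choose hyperplanes $S\subset\Pi$ and $S'\subset\Pi'$ containing $\Pi\cap\Pi'$. We seek a nonzero vector $v$ in a complement of $\Pi+\Pi'$ such that the planes $\langle S,v\rangle$ and $\langle S',v\rangle$ lie in $Y_\tau$.

The sum of the $(r-j)$-th powers of the degrees of these conditions is at most
$$2\sum_id_i^{j-1}\sum_{a=1}^{d_i}a^{r-j}\le\sum_id_i^{r-1}(d_i+1)<n+1-2r.$$
The complement has dimension at least $n+1-2r$, so $v$ exists by Lemma 2.1(1). By the previous paragraph, we may replace $\Pi,\Pi'$ by $\langle S,v\rangle,\langle S',v\rangle$. Their intersection is larger, so after finitely many steps the planes coincide. ∎

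*Proof of Theorem A.* Condition $(*)$ for $r$ implies it for smaller integers, so it suffices to treat $A_r$. Let $h=c_1(\mathcal O(1))$, and let $p_j(\alpha)\in A_{r-j}(T)$ be the pushforward of $h^j\cap\alpha$. By the projective bundle formula [F, Theorem 3.3],
$$(p_0,\dots,p_r):A_r(\mathbb P(V))\longrightarrow\bigoplus_{j=0}^rA_{r-j}(T)$$
is an isomorphism. We must prove the same for $Y$.

We have $p_j(\mathrm{Lin}_{j+1})=0$, and $p_j[\Pi]=[\tau]$ for a $j$-plane $\Pi$ over $\tau$. So it suffices to show that $p_j$ induces an isomorphism
$$\mathrm{gr}_j:=\frac{\mathrm{Lin}_j+\mathrm{Alg}}{\mathrm{Lin}_{j+1}+\mathrm{Alg}}\longrightarrow A_{r-j}(T).$$

Define $\Sigma_j:Z_{r-j}(T)\to\mathrm{gr}_j$ by sending a subvariety to the class of a $j$-plane over its function field. This is well defined by Lemma 7.2. For any $L$ of dimension $r-j$ and any $j$-plane $\Pi$ over $\tau\in T(L)$, we have
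$$\Sigma_j[\tau]=[\Pi].\tag{7.2}$$
To see this, use Lemma 7.2 to compare $\Pi$ with a plane defined over $k(\tau)$. Thus $\Sigma_j$ is surjective, and $p_j\Sigma_j$ is the quotient map. It remains to show that $\Sigma_j$ kills algebraically trivial cycles.

These are generated by differences of fibres $[W_b]-[W_{b'}]$, where $W\subset T\times B$ is a subvariety of dimension $r-j+1$ dominating a smooth projective curve $B$. By Lemma 7.2(1), there is a $j$-plane over the function field of each component of the geometric generic fibre of $W\to B$. These components and planes are defined over a finite extension of $k(B)$.

Finite base change of $B$ does not change the fibre cycles. Treating the components separately, we may therefore assume that there is a $j$-plane over $k(W)$. Its closure $W'\subset F_j\times B$ maps birationally to $W$.

The cycles $[W_b']$ are algebraically equivalent on $F_j$, and they push forward to $[W_b]$. By (7.2), their cylinder images represent $\Sigma_j[W_b]$. Hence $\Sigma_j[W_b]$ is independent of $b$. ∎

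## 8. Proofs of Theorem B and the corollaries

*Proof of Theorem B(1).* Theorem A with $T$ a point gives $A_r(X)=\mathbb Z$. So the degree-zero subgroup $\mathrm{CH}_r(X)_0$ consists of the algebraically trivial classes. It is generated by images of Jacobians of curves, and is therefore divisible.

Since $X$ contains an $r$-plane, $\mathrm{CH}_r(X)_0$ surjects onto $\mathrm{CH}_r(X)/\mathrm{Lin}_r$. It suffices to show that this quotient has finite exponent. For each $j<r$, we find $M_j>0$ such that $M_j\mathrm{Lin}_j\subset\mathrm{Lin}_{j+1}$ modulo rational equivalence.

Let $\Pi,\Pi'\subset X$ be $j$-planes over an algebraically closed field. There is a point $v$ outside their span such that $\langle\Pi,v\rangle$ and $\langle\Pi',v\rangle$ lie in $X$. Indeed, as $r\ge2$, the number of equations on a complement of the span is
$$2\sum_i\binom{d_i+j}{j+1}\le2\sum_i\binom{d_i+r-1}r\le\sum_id_i^{r-1}(d_i+1)<n+1-2r.$$
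So the scheme of such triples $(\Pi,\Pi',v)$ surjects onto $F_j\times F_j$. By Noetherian induction there is an integer $D$ such that, for planes over any field $L$, some $v$ exists over an extension of degree at most $D$.

As in Lemma 7.2, replace $\Pi,\Pi'$ by $\langle S,v\rangle,\langle S',v\rangle$ and repeat. Over an extension $L'/L$ of degree at most $D^{j+1}$, we obtain a chain of $j$-planes from $\Pi$ to $\Pi'$. Consecutive members lie in a common $(j+1)$-plane of $X$.

Now let $L$ have dimension $r-j$. Choose a normal projective model of $L'$ over which all these planes extend to projective bundles. Two consecutive $\mathbb P^j$-bundles are divisors of fibre degree one in a $\mathbb P^{j+1}$-bundle. Their difference is linearly equivalent to the pullback of a divisor on the base. So their images in $\mathrm{CH}_r(X)$ agree modulo $\mathrm{Lin}_{j+1}$.

Take $\Pi'$ defined over $k$. Its cycle over $L'$ is zero, since $r-j\ge1$. Hence $[L':L]\,[\Pi]\in\mathrm{Lin}_{j+1}$ modulo rational equivalence, and $M_j=(D^{j+1})!$ works. ∎

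*Proof of Theorem B(2).* We use the spreading argument of Bloch and Srinivas [BS]. Fix an $r$-plane $\Pi_0\subset X$. Let $Z\subset F_r$ be an irreducible closed subset, with generic plane $\Pi_\eta$.

The field $\overline{\mathbb C(Z)}$ is isomorphic to $\mathbb C$ over a countable field of definition of $X$. So $[\Pi_\eta]-[\Pi_0]$ is torsion over $\overline{\mathbb C(Z)}$, and hence over $\mathbb C(Z)$. Spreading out the rational equivalence shows that one positive integer kills $[\Pi]-[\Pi_0]$ for all $\Pi$ in a dense open subset of $Z$. By Noetherian induction, one positive integer does so for all $r$-planes in $X$.

By part 1, these differences generate $\mathrm{CH}_r(X)_0$. This group is divisible and has finite exponent, so it is zero. The assertion about hypersurfaces follows from the rational result (1.1) of [O] and [HI]. ∎

Corollary C is the case $l=1$, $r=2$ of Theorem B.

*Proof of Corollary D.* Put $Q=\mathcal O^{n+1}/\mathcal O(-1)$ on $\mathbb P^n$, so that $\mathbb P(Q)$ is the variety of pointed lines. Let $P\subset\mathbb P(Q|_X)$ be the universal line over $F(X)$. Its fibres over $X$ are defined in $\mathbb P^{n-1}$ by forms of degrees $1,\dots,d_i$, for each $i$.

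Theorem A gives $A_r(P)\cong A_r(\mathbb P(Q|_X))$. It also gives $A_j(X)\cong A_j(\mathbb P^n)$ for $j\le r$. By the projective bundle formula, $A_r(P)\to A_r(\mathbb P(Q))$ is therefore an isomorphism.

Now apply the projective bundle formula to $P\to F(X)$ and $\mathbb P(Q)\to G(2,n+1)$. It exhibits $A_r(F(X))\to A_r(G(2,n+1))$ as a direct summand of this isomorphism. Over $\mathbb C$, the group $A_r(G(2,n+1))$ injects into homology, so $\mathrm{Griff}_r(F(X))=0$. ∎
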